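\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\divi}{div}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
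\newcommand{\cW}{\mathcal{W}}
\newcommand{\sHom}{\mathcal{H}om}

\begin{document}

\title{Reduced norms of algebras of arbitrary index on surfaces over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a central simple algebra over a number field $k$, and $X$ a smooth projective surface over $k$. We show that a rational function on $X$ is a reduced norm from $A$ as soon as it is one over every completion of $k$ and its divisor raises no obstruction. The index of $A$ is arbitrary, so that reduced norms need not be detected by the usual invariant in Galois cohomology.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a central simple algebra over a number field $k$. For a field $F\supset k$, write $N(F)=\Nrd((A\otimes_k F)^\times)$. The group $F^\times/N(F)$ classifies torsors under $\mathrm{SL}_1(A)$ over $F$. Let $X$ be a smooth, projective, geometrically integral variety over $k$, and let $h\in k(X)^\times$. Say that $h$ is \emph{locally a norm} if $h\in N(k_v(X))$ for every place $v$ of $k$. Say that $h$ is \emph{unramified} if, for every prime divisor $C\subset X$, the index of $A\otimes k(C)$ divides the order of $h$ along $C$. Elements of $N(k(X))$ have both properties.

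On a curve the first property implies the second, because the index of an algebra over a number field is the least common multiple of its local indices. On a surface it does not. Take $A=(-1,-1)$ over $\Q$, so that reduced norms are sums of four squares, and let $h=x^2+y^2+21$. This is locally a norm, since $21$ is a sum of two squares in $\R$ and in $\Q_2$. It is ramified, since the conic $h=0$ has class $(-1,-21)$ and does not split $A$.

Colliot-Th\'el\`ene observed (see \cite{PP}) the following consequence of theorems of Merkurjev--Suslin \cite{MS} and Kato \cite{Kato}.

\begin{theorem}\label{thm:kato}
If $X$ is a curve and the index of $A$ is squarefree, then a function which is locally a norm lies in $N(k(X))$.
\end{theorem}

Indeed, for squarefree index, $h$ is a reduced norm exactly when $[A]\cup(h)$ vanishes in $H^3(k(X),\Q/\Z(2))$, and for curves this group satisfies a Hasse principle. Neither half of the argument extends. The example above violates the Hasse principle for $H^3$. And if $A$ has index $4$ and $C$ is the conic of class $2[A]$, then on $C\times\Pro^1$ the square of the coordinate on $\Pro^1$ has trivial cup product with $[A]$; it is not a reduced norm, because $A\otimes k(C)$ still has index $4$ \cite{SvdB}. An unramified example is given in \S\ref{sec:final}. We prove that the conclusion nevertheless survives.

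\begin{theorem}\label{thm:main}
Let $A$ be any central simple algebra over a number field $k$, and let $X$ be a smooth, projective, geometrically integral surface over $k$. A function $h\in k(X)^\times$ lies in $N(k(X))$ if and only if it is unramified and locally a norm.
\end{theorem}

In particular, an $\mathrm{SL}_1(A)$-torsor on $X$ which has a rational section over every $k_v$ has one over $k$. Applying the theorem to the product of a curve with $\Pro^1$, one also removes the condition on the index from Theorem~\ref{thm:kato}.

The question belongs to a conjecture of Colliot-Th\'el\`ene, according to which Theorem~\ref{thm:kato} holds for torsors under any simply connected group. Parimala and Preeti \cite{PP} proved it for many groups defined over $k$, again over curves. In dimension $d$, Jannsen \cite{Jannsen} proved a Hasse principle for $H^{d+2}$. For surfaces this is one degree too high to bear on reduced norms; the local-global behaviour of $H^3$ on surfaces is instead bound up with the conjectures on zero-cycles \cite{CTS,CTK}. The closest earlier work on surfaces is that of Jannsen and Sujatha \cite{JS}, who treat $A=(-1,-1)$ and $h=-1$ for a large class of $X$. For reduced norms of arbitrary index over function fields of $p$-adic curves, see Parimala--Preeti--Suresh \cite{PPS}, and for reduced norms in higher $K$-theory over global fields, see Matsukawa \cite{Mat}.

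Our proof starts from the remark that $h$ is a determinant, that is, a reduced norm from the split algebra. We join the split algebra to $A$ by a family $A_t$ of cyclic algebras and deform the matrix along with $t$. We insist that the curve on which its norm vanishes should split $A$ throughout. This keeps the class of the norm in $k(X)^\times/N(k(X))$ constant. Class field theory then moves $t$ to points at which $A_t\cong A$. The last step is Salberger's method \cite{Sal}, in the form used over curves in \cite{CT,HW}. The idea of studying a Brauer class by deforming twisted sheaves is familiar from de Jong \cite{dJ} and Lieblich \cite{Lie}.

\section{Preliminary results}

\subsection{Reduced norms and cyclic algebras}

The group $N(F)$ is generated by the norms from the finite extensions of $F$ which split $A$ \cite[\S 2.6]{GS}. Hence it depends only on the Brauer class of $A$, and $\Nm_{F'/F}N(F')\subset N(F)$ for $F'/F$ finite. We may therefore assume that $A$ is a division algebra of degree $n\ge 2$. Note that $F^{\times n}\subset N(F)$. Let $S$ be the finite set of places at which $A$ is not split.

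We use freely the description of the Brauer group of a number field by local invariants, and two of its companions \cite[\S\S 32--33]{Reiner}. First, an element of a number field is a reduced norm if and only if it is positive at the real places where the algebra is not split. Second, $A$ is cyclic. Thus there are a cyclic extension $L/k$ of degree $n$, a generator $\sigma$ of its group, and $b\in k^\times$ such that $A=A_b$, where
\[
A_t=\bigoplus_{i=0}^{n-1}Lw^i,\qquad w^n=t,\qquad wx=\sigma(x)w\quad(x\in L).
\]
This makes sense for $t\in F^\times$, with $L$ replaced by $L\otimes F$. The underlying vector space of $A_t$ is independent of $t$, and its reduced norm $\Nrd_t$ is polynomial in $t$. We have $A_t\cong A\otimes F$ if and only if $t/b$ is a norm from $L\otimes F$. Fix an isomorphism $A_1\cong M_n(k)$.

\subsection{Divisors on affine curves}

Let $\Gamma$ be a smooth affine curve over a field, $\overline\Gamma$ its smooth completion, and $\partial=\overline\Gamma\setminus\Gamma$. Let $\Cl(\Gamma)$ be the group of divisors on $\Gamma$ modulo the divisors of rational functions equal to $1$ on $\partial$. It is also the group of line bundles on $\overline\Gamma$ trivialized along $\partial$.

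\begin{lemma}\label{lem:weil}
Let $\Gamma$ be geometrically connected over $k$, and put $E=k(X)$. Let $\xi$ be a regular function on $\Gamma_E$ which vanishes at no point coming from a closed point of $\Gamma$. Suppose that the residue field of each zero of $\xi$ splits $A$. Then $m\mapsto \Nm_{k(m)(X)/E}\,\xi(m)$ induces a homomorphism $\Cl(\Gamma)/n\to E^\times/N(E)$.
\end{lemma}

\begin{proof}
Let $\varphi\in k(\Gamma)$ be equal to $1$ on $\partial$. By Weil reciprocity, $\xi(\divi\varphi)=\varphi(\divi\xi)$. The points of $\partial$ contribute $1$ to the right side, and the zeros of $\xi$ contribute norms from splitting fields.
\end{proof}

Let $\theta$ be a unit on $\Gamma$. Call a closed point $m$ of $\Gamma$, or of $\Gamma_{k_v}$, \emph{good} if $\theta(m)$ is a norm from $L\otimes k(m)$, where $k(m)$ is the residue field. Call a divisor good if it is supported on good points.

\begin{lemma}\label{lem:salberger}
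Let $\Gamma$ be geometrically connected over $k$, and let $z$ be a divisor on $\Gamma$. If for every $v$ the class of $z$ in $\Cl(\Gamma_{k_v})/n$ contains a good divisor, then so does its class in $\Cl(\Gamma)/n$.
\end{lemma}

\begin{proof}
Fix a closed point $D_1$ of $\Gamma$. Choose a finite set $\Sigma$ of places, containing the archimedean ones and those ramified in $L$, with the following property: $\overline\Gamma$ has a smooth proper model over the $\Sigma$-integers, the closure of $\partial$ is \'etale and misses the closures of $z$ and $D_1$, and $\theta$ is a unit away from it. Put $z'=z+jnD_1$ with $j$ large. Let $V$ be the affine space of sections of $\cO(z')$ on $\overline\Gamma$ which equal $1$ on $\partial$. By Riemann--Roch on the fibres of the model, $V$ has an integral point at each $v\notin\Sigma$.

Let $v\in\Sigma$. By hypothesis $z'$ is equivalent over $k_v$ to $G+nD$, with $G$ good and effective and $D$ of degree as large as we please. Over $L\otimes k_v$, choose a general effective divisor on $\Gamma$ equivalent to $D$. Its $n$ conjugates are pairwise disjoint, so the residue field of each point of its norm contains a factor of $L\otimes k_v$. This norm is thus a good effective divisor equivalent to $nD$. We obtain $\varphi_v\in V(k_v)$ whose divisor of zeros is good. The same holds for all sections close to $\varphi_v$: a nearby zero has a residue field containing that of the old zero, by Krasner's lemma, and the value of $\theta$ changes by an $n$th power.

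Pick $v_0\notin\Sigma$ split completely in $L$. By strong approximation there is $\varphi\in V(k)$ close to $\varphi_v$ for $v\in\Sigma$ and integral outside $\Sigma\cup\{v_0\}$. Let $m$ be a zero of $\varphi$. Then $\theta(m)$ is a local norm at the places above $\Sigma\cup\{v_0\}$. At any other place, $m$ does not meet $\partial$ in the model, so $\theta(m)$ is a unit and again a local norm. By the Hasse norm theorem $m$ is good.
\end{proof}

\subsection{Twisted sheaves}\label{sec:twisted}

Let $K\supset k$ be a field, and put $\cA=A\otimes_k\cO_{X_K}$. An \emph{$A$-sheaf} is a coherent right $\cA$-module. An \emph{$A$-bundle of rank $r$} is an $A$-sheaf which is locally free of rank $rn^2$ over $\cO$. It is then locally isomorphic to $\cA^r$, because projective modules over an Azumaya algebra on a local ring are determined by their rank. Taking reduced norms of transition matrices gives a line bundle $\Nrd\cE$, and a map $\phi\colon\cE\to\cE'$ of $A$-bundles of the same rank gives a map $\Nrd\phi$ of line bundles. If $\phi$ is injective, its \emph{divisor} is the divisor of zeros of $\Nrd\phi$.

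\begin{lemma}\label{lem:bundle}
If $h$ is unramified, there is an $A$-bundle $\cE\subset A\otimes k(X)$ of rank one with $\Nrd\cE=h\cO_X$.
\end{lemma}

\begin{proof}
Let $C$ be a prime divisor, $R$ its local ring, and $i$ the index of $A\otimes k(C)$. The preimage in $A\otimes R$ of a maximal right ideal of $A\otimes k(C)$ has colength $ni$ over $R$. It is principal, and the reduced norm of a generator has order $i$. Hence some $\gamma_C\in(A\otimes k(X))^\times$ has a reduced norm of the same order as $h$, and we take $\gamma_C=1$ when that order is zero. The lattices $\gamma_C(A\otimes R)$ define a reflexive $A$-sheaf, which is locally free because $X$ is a smooth surface.
\end{proof}

From now on $h$ is unramified and locally a norm, and $\cE$ is as in the lemma. Choose two general pencils of hypersurface sections of large degree, blow up their base points, and pull back $\cE$. We may thus assume that there is a finite morphism $(u_1,u_2)\colon X\to\Pro^1\times\Pro^1$, and that each $u_i$ has geometrically connected fibres. Write $\cO(i,j)$ for the pullback of the usual line bundle and $\cO(i)=\cO(i,i)$. Then $\cO(1)$ is ample and globally generated. Fix a nonzero section $s$ of $\cO(1)$. A binary form in $u_i$ is called \emph{regular} if it is separable and the fibres of $u_i$ over its roots are smooth.

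An \emph{$A$-line bundle} on an effective divisor $D$ is an $A\otimes\cO_D$-module which is locally free of rank $n$ over $\cO_D$. If one exists, all residue fields of $D$ split $A$. Over $\overline K$, Morita equivalence turns $A$-bundles into vector bundles and $A$-line bundles into line bundles. Call $\phi\colon\cE'\to\cE''$ \emph{simple} if the ranks agree, $\phi$ is injective, and the corresponding map of vector bundles has corank at most one at every point. This is an open condition in families. The cokernel of a simple map is an $A$-line bundle on its divisor.

The word ``general'' will mean ``outside a proper Zariski closed subset''. A general element of a vector space defined over $k$ can be chosen over $k$, even when conditions are imposed over each of the fields $k_v$, $v\in S$.

\begin{lemma}\label{lem:simple}
\begin{enumerate}
\item If $\cE'$ and $\cE''$ have the same rank and $\sHom(\cE',\cE'')$ is globally generated, then a general map $\cE'\to\cE''$ is simple.
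\item Let $\phi\colon\cE'\to\cE''$ and $\psi\colon\cG'\to\cG''$ be simple, with no component common to their divisors. If $\sHom(\cG',\cE'')$ is globally generated, then $\left(\begin{smallmatrix}\phi&\eta\\0&\psi\end{smallmatrix}\right)$ is simple for general $\eta$.
\item Let $\iota\colon\cE'\to\cA(i,j)^r$ be simple, and let $G$ be a general $r\times r$ matrix over $A$ of binary forms of a given positive degree, in one of the variables $u_1$, $u_2$. Then $G\iota$ is simple, and $\Nrd G$ is regular and prime to any given nonzero form.
\end{enumerate}
\end{lemma}

\begin{proof}
Work over $\overline K$. Matrices of corank at least two have codimension $4>\dim X$, which gives (1). In (2), we need only that $\eta$ map $\ker\psi$ nontrivially to $\coker\phi$ at the finitely many points common to the two divisors. For (3), a diagonal $G$ satisfies the conditions on $\Nrd G$, and can be chosen so that its divisor shares no component with that of $\iota$. Multiplying it on the right by a general constant matrix moves $\ker G$ off the image of $\iota$ at the points common to the two divisors.
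\end{proof}

In (2) and (3), the cokernel $\cF$ of the new map is an extension $0\to\cF'\to\cF\to\cF''\to0$ of the two old cokernels. If these live on $D'$ and $D''$, then
\begin{equation}\label{eq:restrict}
\cF|_{D''}=\cF'',\qquad \cF|_{D'}=\cF'(D'').
\end{equation}

\section{From chains of lines to a curve}

Two $K$-points of a variety $M$ are \emph{joined by a chain} if there are morphisms $c_1,\dots,c_l\colon\Aff^1_K\to M_K$ with $c_j(1)=c_{j+1}(0)$, such that $c_1(0)$ and $c_l(1)$ are the two points. In this section we replace chains given over the fields $k_v$ by a single curve over $k$.

\begin{proposition}\label{prop:curve}
Let $M$ be a smooth quasi-projective $k$-scheme and $m_0\in M(k)$. For each $v\in S$, let $m_v\in M(k_v)$ be joined to $m_0$ by a chain. Then there are neighbourhoods $\Omega_v\subset M(k_v)$ of the $m_v$ with the following property.

Let $k'/k$ be a finite extension with places $w_v\mid v$ such that $k'_{w_v}=k_v$, and let $m'\in M(k')$ have its image $m'_v$ at $w_v$ in $\Omega_v$, for all $v\in S$. Then there are a smooth, affine, geometrically connected curve $\Gamma$ over $k$ and a morphism $\Gamma\to M$, such that $m_0$ and $m'$ lift to closed points of $\Gamma$ with residue fields $k$ and $k'$, and $m_0=m'_v$ in $\Cl(\Gamma_{k_v})/n$ for all $v\in S$.
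\end{proposition}

\subsection{Two local lemmas}

Let $K=k_v$. For a separated scheme $p\colon Z\to\operatorname{Spec}K$ of finite type, put $H^2_c(Z)=H^2(K,Rp_!\mu_n)$. This is covariant for open immersions. A rational point $x$ at which $Z$ is a smooth curve has a cycle class $[x]\in H^2_c(Z)$. If $Z$ is a smooth affine curve, the Kummer sequence for units equal to $1$ on $\partial$ shows that the cycle class embeds $\Cl(Z)/n$ in $H^2_c(Z)$.

Let $M$ be a smooth affine $K$-variety of dimension $d$, and $P$ a finite-dimensional space of morphisms $M\to\Aff^{d-1}$. Consider triples $(\pi,x,y)\in P\times M(K)^2$ such that $\pi$ vanishes and is smooth at $x$ and $y$. Call such a triple \emph{balanced} if $[x]=[y]$ in $H^2_c(\pi^{-1}(0))$. The next lemma is the rigidity argument of Suslin and Voevodsky \cite{SV}.

\begin{lemma}\label{lem:rigid}
Every triple close enough to a balanced triple is balanced.
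\end{lemma}

\begin{proof}
Let $B$ be the scheme of triples and $p$ the universal family of zero schemes. The two sections define a class $[x]-[y]\in H^2(B,Rp_!\mu_n)$ whose formation commutes with base change. If it vanishes at a point of $B(K)$, it vanishes over the henselization there, hence over an \'etale neighbourhood with the same residue field. The $K$-points of such a neighbourhood cover an open subset of $B(K)$ around the given point.
\end{proof}

\begin{lemma}\label{lem:annulus}
Let $K$ be nonarchimedean. There is $\rho\in(0,1)$, depending only on $K$ and $n$, with the following property. Suppose that the analytification of a smooth affine curve $Z$ contains an open annulus $r_1<|x|<r_2$. Let $x_1,x_2$ be $K$-points with $r_1/\rho<|x_i|<\rho r_2$ and $x_1/x_2\in K^{\times n}$. Then they have the same class in $\Cl(Z)/n$.
\end{lemma}

\begin{proof}
The function $\varphi=(x-x_1)/(x-x_2)$ is close to $1$ near the outer end of the annulus, and close to $x_1/x_2$ near the inner end. For $\rho$ small, the binomial series gives an $n$th root of $\varphi$ outside a closed subannulus $U$. Use this root to glue the trivial bundles on the open annulus and on $\overline Z^{\mathrm{an}}\setminus U$. The result is a line bundle trivialized along $\partial$, whose $n$th power is the one attached to the difference of the two points. It is algebraic by GAGA \cite[\S3.4]{Ber}.
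\end{proof}

\subsection{Construction of the curve}

\begin{proof}[Proof of Proposition~\ref{prop:curve}]
We may assume that $M$ is connected. A chain is a morphism $T_v\to M_{k_v}$, where $T_v$ is the nodal affine curve obtained by gluing the lines. By Jouanolou's trick, some torsor under a vector bundle on $M$ is affine. Replace $M$ by the product of this torsor with a large affine space. The point $m_0$ lifts, and each chain lifts to a closed immersion starting at the chosen lift. Since the fibres are affine spaces, a point $m'$ close to the $m_v$ lifts to a closed point with residue field $k'$, close to the lifted $m_v$. So we assume that $M$ is affine of dimension $d$, that $T_v\subset M_{k_v}$, and that $m'$ is a closed point.

Fix $v\in S$ and put $K=k_v$. The curve $T_v$ is a local complete intersection, and every vector bundle on it is trivial. Lifting a basis of its conormal bundle, we get $\pi_0\colon M_K\to\Aff^{d-1}$ whose zero scheme has $T_v$ as a connected component. Let $P$ be a finite-dimensional space of maps vanishing at $m_0$ and $m_v$, which contains $\pi_0$ and takes all values at any finite set of other points of bounded degree. A general member of $P$ has smooth zero scheme. \'Etale locally at the $j$th node of $T_v$, the family of zero schemes is given by $x_jy_j=\epsilon_j(\pi)$, and the functions $\epsilon_j$ have independent differentials at $\pi_0$. We scale the coordinates so that, to first order, $x_j=1-\tau$ on the $j$th line and $y_j=\tau$ on the next one, where $\tau$ is the coordinate on $\Aff^1$.

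Let $\delta\in K^{\times n}$ be small. On the $j$th line mark the points $p_j\colon\tau=\delta$ and $q_j\colon\tau=1-\delta$, except that we take $p_1=m_0$ and $q_l=m_v$. The function $(\tau-p_j)/(\tau-q_j)$ equals $1$ at infinity, and its values at the nodes on that line are $n$th powers. Hence $[p_j]=[q_j]$ on the line minus its nodes, and $(\pi_0,p_j,q_j)$ is balanced.

Choose $\pi\in P$ very close to $\pi_0$, with smooth zero scheme $Z$ and with every $\epsilon_j(\pi)$ in $K^{\times n}$. Move the marked points slightly so that they lie on $Z$, keeping $m_0$ and $m_v$. By Lemma~\ref{lem:rigid}, $[p_j]=[q_j]$ on $Z$. We claim that $[q_j]=[p_{j+1}]$ as well. If $K$ is nonarchimedean, $Z^{\mathrm{an}}$ contains the annulus $|\epsilon_j(\pi)|/r<|x_j|<r$, with $r$ independent of $\delta$ and $\pi$. The values $x_j(q_j)$ and $x_j(p_{j+1})=\epsilon_j(\pi)/y_j(p_{j+1})$ are $n$th powers, so Lemma~\ref{lem:annulus} applies. If $K=\R$, then $n$ is even and $\epsilon_j(\pi)>0$. The two points then lie on the same arc of $Z(\R)$, and Lemma~\ref{lem:rigid} applies. Thus $(\pi,m_0,m_v)$ is balanced.

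Choose a function $\ell$ with $\ell(m_0)=0$ and $\ell(m_v)=1$, and put $\pi_y=\pi-\pi(y)\ell/\ell(y)$. By Lemma~\ref{lem:rigid}, $(\pi_y,m_0,y)$ is balanced for all $y$ in a neighbourhood $\Omega_v$ of $m_v$, which we take not to contain $m_0$.

Now let $m'$ be as in the statement, and take $y=m'_v$. Multiply $\pi_y$ by a function which equals $1$ on $\pi_y^{-1}(0)$ and vanishes at those points of $m'\otimes k_v$ which are not on $\pi_y^{-1}(0)$. This only adds a disjoint piece to the zero scheme, so the triple stays balanced, and the new map vanishes on $m_0$ and on all of $m'\otimes k_v$. Do this for each $v\in S$. Choose a finite-dimensional $k$-space $P'$ of maps vanishing at $m_0$ and $m'$, whose extension to each $k_v$ contains the map just constructed, and whose general member has a smooth curve as zero scheme. By weak approximation and Lemma~\ref{lem:rigid}, some $\pi'\in P'$ has such a zero scheme and makes $(\pi',m_0,m'_v)$ balanced for all $v\in S$.

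Let $\Gamma$ be the connected component of that curve through $m_0$. It is geometrically connected. It contains $m'$, since otherwise $m_0-m'_v$ would have degree $1$ on it, and $n\geq2$.
\end{proof}

\section{Deforming the bundle over the completions}

\subsection{Oriented bundles}

Let $K\supset k$ be a field. An \emph{orientation} of an $A$-bundle $\cG$ is an isomorphism $\Nrd\cG\cong\cO(nj)$ for some $j$. Direct sums of sheaves $\cA(j)$ have an evident orientation; we call them \emph{standard}. We orient $\cE$ by division by $h$. The norm of a map of oriented bundles of equal rank is a section of some $\cO(nj)$.

Let \emph{homotopy} be the equivalence relation on oriented $A$-bundles generated by two moves: passing between the fibres at $0$ and $1$ of an oriented $A$-bundle on $X_K\times\Aff^1$, and multiplying the orientation by an element of $N(K)$. Moves of the second kind can always be postponed to the end. Homotopy classes form a commutative monoid under direct sum, and we write $\mathfrak K$ for its group completion. Scaling the extension class shows that an extension is homotopic to the direct sum of its ends. Every $A$-bundle is a quotient of $\cA(-e)^r$ when $e$ and then $r$ are large. Therefore two oriented bundles with the same class in $\mathfrak K$ become homotopic on adding $\cA(-e)^r$, when $e$ and then $r$ are large.

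Let $\mathfrak T$ be the Grothendieck group of torsion $A$-sheaves. Call a torsion $A$-sheaf $\cF$ \emph{pure} if it has no nonzero subsheaf of finite length. In that case the kernel $\cK$ of a surjection from a standard bundle $\cB$ to $\cF$ is an $A$-bundle. The divisor of $\cK\to\cB$ depends only on the class of $\cF$ in $\mathfrak T$, since its multiplicities are the generic lengths of $\cF$ divided by $n$. Suppose that this divisor is cut out by a section $f$ of some $\cO(nj)$. Orient $\cK$ so that the inclusion has norm $f$, and put
\[
[\cF,f]=[\cB]-[\cK]\in\mathfrak K .
\]

\begin{lemma}\label{lem:K}
The element $[\cF,f]$ depends only on $f$ and on the class of $\cF$ in $\mathfrak T$. Moreover $[\cF\oplus\cF',ff']=[\cF,f]+[\cF',f']$.
\end{lemma}

\begin{proof}
Given a second surjection $\cB'\to\cF$, the kernel of $\cB\oplus\cB'\to\cF$ is an extension of $\cB'$ by $\cK$, compatibly with orientations. So $[\cF,f]$ does not depend on the surjection, and additivity follows.

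Subsheaves and extensions of pure sheaves are pure, and every torsion sheaf is a quotient of a pure sheaf $\cA(-e)^r|_D$ with $D\in|\cO(j)|$. By the resolution theorem \cite[II.7]{Wei}, $\mathfrak T$ is also the Grothendieck group of pure sheaves. Suppose then that $\cF$ and $\cF'$ have the same class. There is a pure $\cW$ such that one can pass from $\cF\oplus\cW$ to $\cF'\oplus\cW$ in finitely many steps, each of which replaces an extension of pure sheaves by the direct sum of its ends, or conversely. Adding to $\cW$ the kernel of a surjection $\cA(-e)^r|_D\to\cW$, we may assume that the divisor of $\cW$ is cut out by a section $f_1$ of some $\cO(nj)$. Each step is realized by a flat family of pure sheaves over $\Aff^1$ with constant divisor $\divi(ff_1)$. Resolving this family by a standard bundle gives a homotopy of the kernels. Hence $[\cF\oplus\cW,ff_1]=[\cF'\oplus\cW,ff_1]$.
\end{proof}

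\subsection{Using the local hypothesis}\label{sec:local}

Let $v\in S$ and write $h=\Nrd\gamma$ with $\gamma\in A\otimes k_v(X)$. Multiplication by $\gamma^{-1}$ is a rational map $\cE\dashrightarrow\cA$ of norm $1$. Choose a nonzero section $y$ of some $\cO(j)$ which clears its poles, and put
\[
\cQ=\coker(y\gamma^{-1}\colon\cE\to\cA(j)),\qquad \cQ'=\coker(y\colon\cA\to\cA(j)).
\]
Both maps have norm $y^n$. By localization and d\'evissage \cite[II.6]{Wei}, $[\cQ]-[\cQ']\in\mathfrak T$ is a combination of sheaves of finite length.

Let $Y$ be the Severi--Brauer variety of $A$. A closed point $p$ of $(X\times Y)_{k_v}$ carries a right ideal $I_p\subset A\otimes k(p)$ of dimension $n$, which we view as an $A$-sheaf on $X_{k_v}$. The resulting map from zero-cycles to $\mathfrak T$ respects rational equivalence, as one sees by pushing forward from the curves on which an equivalence takes place. Its image contains every simple $A$-sheaf, because over any field $Y$ has a point whose degree is the index of $A$. So $[\cQ]-[\cQ']$ comes from a zero-cycle.

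Put this cycle on a smooth, geometrically connected curve in $(X\times Y)_{k_v}$ on which $u_1$ is not constant. There it is equivalent to $z_v^+-z_v^-$, where $z_v^\pm$ are general members of complete linear systems of large degree. Then $z_v^++z_v^-$ is reduced, and $u_1$ embeds it in $\Pro^1$, away from the critical values of $u_1\colon X\to\Pro^1$. In particular we may also view $z_v^\pm$ as subschemes of $X_{k_v}$. Since
\[
n(\deg z_v^+-\deg z_v^-)=\chi(\cQ)-\chi(\cQ')=\chi(\cA)-\chi(\cE),
\]
we can arrange that the degrees $l^\pm=\deg z_v^\pm$ do not depend on $v$.

Fix $a>2(l^++l^-)$. Let $U$ be the $k$-variety of triples $(z^+,z^-,g)$ such that:
\begin{itemize}
\item[U1.] $z^\pm\subset X\times Y$ are disjoint reduced subschemes of degrees $l^\pm$, and $u_1$ embeds their union in $\Pro^1$;
\item[U2.] $g$ is a binary form of degree $a$ in $u_1$ with coefficients in $A$, and $g(u_1(p))I_p=0$ for all $p\in z^+\cup z^-$;
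\item[U3.] $\Nrd g$ is regular.
\end{itemize}
The linear conditions in U2 are independent. So $U$ is open in a vector bundle over an open subset of a product of symmetric powers of $X\times Y$, and it is smooth and irreducible.

There is a point $(z_v^+,z_v^-,g_v)\in U(k_v)$. Indeed, subject to U2, the $1$-jet of $g$ at any further point of $\Pro^1$ is arbitrary, and a double root of $\Nrd g$ there is a condition of codimension two. At the points $u_1(p)$ a general jet allowed by U2 gives a simple root. So a general $g$ satisfying U2 satisfies U3.

By Lemma~\ref{lem:simple}(3), choose a form $g'$ of degree $a$ in $u_2$, with coefficients in $A$, such that for all $v\in S$ the map $g'g_v\colon\cA\to\cA(a)$ is simple, and $\Nrd g'$ is regular and does not vanish on $z_v^\pm$. Then $z_v^\pm$ lie in the smooth locus of the divisor of $g'g_v$, and we may define an $A$-line bundle on that divisor by
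\[
\cF_v=\coker(g'g_v)\otimes\cO(z_v^+-z_v^-).
\]

\begin{proposition}\label{prop:homotopy}
There are positive integers $e,r,e',r'$ and, for each $v\in S$, an oriented $A$-bundle $\cK_v$ with a simple map $\iota_v\colon\cK_v\to\cA(-e)^r$ of norm $\Nrd(g'g_v)$ and cokernel $\cF_v$, such that
\[
\cE_0=\cE\oplus\cA(-e)^r\oplus\cA(-e')^{r'}
\quad\text{and}\quad
\cE_v=\cK_v\oplus\cA(a)\oplus\cA(-e')^{r'}
\]
are homotopic over $k_v$.
\end{proposition}

\begin{proof}
By construction, the pure sheaves $\cQ\oplus\coker(g'g_v)$ and $\cQ'\oplus\cF_v$ have the same class in $\mathfrak T$. Lemma~\ref{lem:K}, with $f=y^n\Nrd(g'g_v)$, gives
\[
[\cA(j)]-[\cE]+[\cA(a)]-[\cA]=[\cA(j)]-[\cA]+[\cF_v,\Nrd(g'g_v)].
\]
Choose surjections $\cA(-e)^r\to\cF_v$, with $e$ and $r$ independent of $v$, and let $\cK_v$ be the kernels. The equation becomes $[\cE\oplus\cA(-e)^r]=[\cK_v\oplus\cA(a)]$. Now take $e'$ and then $r'$ large.
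\end{proof}

\section{Proof of the main theorem}

\subsection{Families of matrices}\label{sec:families}

For each $v\in S$, the homotopy of Proposition~\ref{prop:homotopy} is a finite sequence of families over $\Aff^1$. It leads from $\cE_0$ to $\cE_v$, the orientation of the latter being multiplied by an element of $N(k_v)$. We call the fibres at $0$ and $1$ of these families the \emph{vertices}. Let $\cT=\cA(d)^{r+r'+1}$, with $d$ large.

At each vertex we choose a simple map to $\cT$. At $\cE_0$ we choose a map $\phi_0$ defined over $k$, and at the intermediate vertices we choose any map given by Lemma~\ref{lem:simple}(1). At $\cE_v$ we proceed summand by summand. Start from $\iota_v$ and from the identity maps of the other two summands. Compose each with a general matrix of forms in $u_1$ and then with one in $u_2$, so as to land in a sum of copies of $\cA(d)$. These six matrices are chosen over $k$ and are the same for all $v$. Then assemble the three composites into a triangular map $\phi_v$, which is simple by Lemma~\ref{lem:simple}.

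The norms of all these maps are sections of one line bundle $\cO(nc)$. We have
\begin{equation}\label{eq:start}
\Nrd\phi_0/s^{nc}\in h\,N(k(X)),
\end{equation}
by the choice of the orientation of $\cE$, and
\[
\Nrd\phi_v=\lambda_v\,\Nrd g_v(u_1)\,\alpha_1(u_1)\,\beta_1(u_2),\qquad\lambda_v\in N(k_v),
\]
where $\alpha_1$ and $\beta_1$ are forms over $k$.

Next we interpolate. Let $\cG$ be one of the families. As $d$ is large, the maps $\cG_\tau\to\cT$ form a vector bundle on $\Aff^1$, necessarily trivial. In each fibre the maps which are not injective have codimension at least two, as one sees by evaluating at two points of $X$. Take a section with the chosen values at $0$ and $1$, and add $\tau(\tau-1)$ times a general constant section. We get maps $\phi_\tau$ which are injective for \emph{every} $\tau\in\overline{k_v}$.

Finally, by Lemma~\ref{lem:simple}(3), choose over $k$ simple maps $\cA(d-c)\to\cA(d)$ with norms $\alpha_i(u_1)\beta_i(u_2)$, for $2\le i\le n$, each the composite of a form in $u_1$ and a form in $u_2$. Assemble them into a simple triangular map $\psi$. For general choices, and a general $\eta$ over $k$, the map
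\[
\Phi_\tau=\begin{pmatrix}\phi_\tau&\eta\\0&\psi\end{pmatrix}
\]
is simple at every vertex. Put $\alpha=\alpha_1\cdots\alpha_n$ and $\beta=\beta_1\cdots\beta_n$. These are products of reduced norms of matrices of forms over $A$, and we may assume that $\alpha\Nrd g_v$ and $\beta$ are regular. The purpose of $\psi$ is that now
\begin{equation}\label{eq:H}
\Nrd\Phi_\tau=\det H_\tau,\qquad H_\tau=\diag(\Nrd\phi_\tau,\ \alpha_2\beta_2,\ \dots,\ \alpha_n\beta_n),
\end{equation}
and $H_\tau$ is a section of $A_1\otimes\cO(nc)$.

\subsection{The parameter space}

Let $\Theta$ be the variety of pairs $(t,H)$, where $t\in\G_m$, $H\in A_t\otimes H^0(X,\cO(nc))$ and $\Nrd_tH\ne0$. It is open in an affine space, and $\Nrd_tH$ defines a morphism from $\Theta$ to the linear system $\Lambda=|\cO(n^2c)|$.

The sheaves $\coker\Phi$ at the vertices all have the same Hilbert polynomial. For integers $\mu$ and $\nu$, let $Q\to\Lambda$ be the scheme parametrizing a curve $D\in\Lambda$ with a quotient $\cA(-\mu)^\nu\to\cF$, where $\cF$ is an $A$-line bundle on $D$ with this Hilbert polynomial and $H^1(\cF(\mu))=0$. It is locally closed in a relative Quot scheme, so it is quasi-projective. It is smooth over $\Lambda$: the obstruction to lifting $\cF$ along a small deformation of $D$ lies in $H^2(D,\cO_D)=0$, and the $\nu$ sections of $\cF(\mu)$ which give the quotient map lift because $H^1$ vanishes. Hence
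\[
M^\circ=\Theta\times_\Lambda Q
\]
is smooth. By resolution of singularities, embed it as a dense open subset of a smooth scheme $M$ which is projective over $\Theta$.

Take $\mu$ and then $\nu$ large, and at each vertex choose $\nu$ generating sections of $(\coker\Phi)(\mu)$, over $k$ for the vertex $\cE_0$. By \eqref{eq:H}, each vertex now gives a point of $M^\circ$ with $t=1$. Let $m_0\in M^\circ(k)$ and $m_v\in M^\circ(k_v)$ be the points given by $\cE_0$ and $\cE_v$.

\begin{lemma}\label{lem:chain}
For each $v\in S$, the points $m_0$ and $m_v$ are joined by a chain in $M$.
\end{lemma}

\begin{proof}
Each family gives a morphism $\Aff^1\to\Theta$, $\tau\mapsto(1,H_\tau)$. Over a Zariski neighbourhood of $\{0,1\}$, the maps $\Phi_\tau$ are simple and their cokernels form a flat family of $A$-line bundles. The sections chosen at $0$ and $1$ extend to this family, by the vanishing of $H^1$. So the morphism lifts to $M^\circ$ on a neighbourhood of $\{0,1\}$, with the right values there. The lift extends to $\Aff^1\to M$ because $M$ is proper over $\Theta$.
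\end{proof}

For a point $m=(t,H,\dots)$ of $M$ with values in a field $F$, put
\[
\xi(m)=\Nrd_t(H)/s^{n^2c}\in F(X)^\times .
\]
By \eqref{eq:start} and \eqref{eq:H}, it remains to prove that $\xi(m_0)\in N(k(X))$.

\subsection{An auxiliary point}

The matrix at $m_v$ is a product $H_{v,1}(u_1)H_{v,2}(u_2)$ of diagonal matrices of binary forms of degree $nc$, with
\begin{equation}\label{eq:dets}
\det H_{v,1}=\lambda_v\,\alpha\Nrd g_v,\qquad \det H_{v,2}=\beta .
\end{equation}
For matrices in one variable, the algebra can be changed without moving the zeros.

\begin{lemma}\label{lem:onevar}
Let $Z$ be the variety of pairs $(t,H)$, where $H$ is a binary form of degree $j\geq1$ with coefficients in $A_t$ and $\Nrd_tH$ is separable. The morphism $Z\to\G_m\times\Pro^{nj}$ sending $(t,H)$ to $t$ and the divisor $D$ of $\Nrd_tH$ is smooth. If $(t,D)$ is defined over a field $F$, with $D$ reduced, and if the residue fields of $D$ split $A_t$, then the fibre over $(t,D)$ is an $F$-rational variety.
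\end{lemma}

\begin{proof}
Over an algebraic closure, $H$ is a matrix with a kernel line at each of the $nj$ points of $D$. If a row $R$ of forms of degree $j$ kills all these lines, then $RH^{-1}$ has no poles and is constant. So the rows of $H$ are a basis for the space of such $R$. Conversely, suppose that lines are given at the points of $D$, that this space has the expected dimension $n(j+1)-nj=n$, and that a basis of it has nonzero determinant. Then the divisor of that determinant is $D$. These are open conditions on the lines, and diagonal matrices show that they can be met.

It follows that $Z$ is a $\mathrm{GL}_1(A_t)$-torsor over a fibrewise dense open subset of the Weil restriction, along the universal reduced divisor $D$, of the Severi--Brauer variety of $A_t$. This gives smoothness. Under the last hypothesis the Weil restriction is that of a projective space, and the torsor is generically trivial by Hilbert's Theorem~90.
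\end{proof}

\begin{proposition}\label{prop:aux}
Let $\Omega_v\subset M^\circ(k_v)$ be neighbourhoods of the $m_v$. There are a finite extension $k'/k$, places $w_v\mid v$ for $v\in S$, and a point $m'\in M^\circ(k')$ such that:
\begin{itemize}
\item[C1.] $k'_{w_v}=k_v$, and the image of $m'$ at $w_v$ lies in $\Omega_v$;
\item[C2.] $t(m')/b$ is a local norm from $L\otimes k'$ at every place other than the $w_v$;
\item[C3.] $\xi(m')\in N(k'(X))$.
\end{itemize}
\end{proposition}

\begin{proof}
We choose first the curve and its sheaf, then the algebra, and last the matrix.

Let $U'\subset U$ be the open set on which $\alpha\Nrd g$ is separable. Map $U'$ to $\Lambda$ by sending $(z^+,z^-,g)$ to the curve $\alpha\beta\Nrd g=0$. This curve is reduced, and its geometric components are smooth fibres of $u_1$ and $u_2$. The triple $(z_v^+,z_v^-,g_v)$ and the point $m_v$ define a $k_v$-point $x_v$ of $U'\times_\Lambda Q$.

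We claim that the $x_v$ all lie on one irreducible open $k$-subscheme $W$. The sheaf at $x_v$ is built by successive extensions from the cokernels of $g_v$ and of a fixed list of one-variable matrices over $k$, together with the twist by $z_v^+-z_v^-$. On each component of its support, the cokernel of a one-variable matrix is a constant module tensored with a line bundle $\cO(i,j)$ which does not depend on $v$. By \eqref{eq:restrict}, the degree of our sheaf on a geometric component therefore depends only on the matrix from which that component comes and, for the components coming from $g_v$, on whether it meets $z_v^+$, $z_v^-$, or neither. The rule is the same for all $v$.

Let $W\subset U'\times_\Lambda Q$ be the open subscheme on which the degrees obey this rule. It is smooth over $U'$. Its nonempty geometric fibres are irreducible: line bundles of given multidegree form a connected component of the Picard scheme, and the generating sections range over an open subset of a vector space of constant dimension. As $U'$ is irreducible, so is $W$.

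Choose a dense open subset of $W$ which is finite and \'etale over an open subset of an affine space, and move the $x_v$ slightly into it. Hilbert's irreducibility theorem is compatible with weak approximation \cite{Eke}. Together with the implicit function theorem, it yields a closed point $x'$ of $W$, with residue field $k'$, and places $w_v$ with $k'_{w_v}=k_v$ at which $x'$ is as close as we like to $x_v$. Let $(z^+,z^-,g)$ be its image in $U'(k')$, and put $q_1=\alpha\Nrd g$ and $q_2=\beta$. Each root of $q_i$ is a simple root of a reduced norm, so its residue field splits $A$.

The invariants of $A\otimes k'$ at the places $w_v$ are those of $A$ at the places of $S$, and so they add up to zero. Hence there is a class $B\in\Br k'$ which vanishes at the $w_v$ and agrees with $A\otimes k'$ at all other places. Any finite extension of $k'$ which splits $A$ splits $B$ locally everywhere, and therefore splits $B$. In particular $L\otimes k'$ splits $B$, so $B=[A_{t'}]$ for some $t'\in k'^\times$. This $t'$ satisfies C2. It is a local norm at each $w_v$, so after multiplying it by a global norm we may assume that it is as close as we like to $1$ at the $w_v$.

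For $i=1,2$, consider the fibre over $(t',\divi q_i)$ in Lemma~\ref{lem:onevar}. By smoothness and \eqref{eq:dets}, it has a point close to $H_{v,i}$ at each $w_v$. The residue fields of $\divi q_i$ split $B$, so this fibre is smooth and rational and satisfies weak approximation. We obtain forms $H'_i$ over $k'$, close to $H_{v,i}$ at each $w_v$, with
\[
\Nrd_{t'}H'_i=\kappa_iq_i,\qquad \kappa_i\in k'^\times .
\]
The pair $(t',H'_1(u_1)H'_2(u_2))$ and the image of $x'$ in $Q$ define a point $m'\in M^\circ(k')$. It satisfies C1 if all the approximations are close enough.

For C3 it suffices to show that $\kappa_i\in N(k')$, that is, that $\kappa_i$ is positive at every real place $w$ where $A\otimes k'$ is not split. If $w=w_v$, then by \eqref{eq:dets}, $\kappa_1$ is close to $\lambda_v>0$ and $\kappa_2$ is close to $1$. Otherwise $B$ is not split at $w$ either. Then both $q_i$ and $\Nrd_{t'}H'_i$ are nonnegative on real arguments, and again $\kappa_i>0$.
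\end{proof}

\subsection{End of proof}

By Lemma~\ref{lem:chain}, Proposition~\ref{prop:curve} applies to $M$, $m_0$ and the $m_v$. Take the neighbourhoods $\Omega_v$ which it provides, shrunk so as to lie in $M^\circ$. Let $m'$ be given by Proposition~\ref{prop:aux}, and let $\Gamma\to M$ be the resulting curve.

We apply Lemma~\ref{lem:salberger} to $\theta=t/b$ and $z=m_0-m'$. If $v\notin S$, then $b$ is a local norm at $v$, so $m_0$ is good over $k_v$; all the points of $m'\otimes k_v$ are good by C2. If $v\in S$, then $m_0-m'_v$ vanishes in $\Cl(\Gamma_{k_v})/n$, and the other points of $m'\otimes k_v$ are good by C2. The lemma gives a good divisor $G$ on $\Gamma$ such that
\begin{equation}\label{eq:final}
m_0=m'+G\quad\text{in }\Cl(\Gamma)/n .
\end{equation}

Now regard $\xi$ as a regular function on $\Gamma_{k(X)}$. It does not vanish at a closed point of $\Gamma$, by the definition of $\Theta$. Its zeros are therefore generic points of the curve $\Nrd_tH=0$ in $X_{k(\Gamma)}$. The generic point of $\Gamma$ maps to $M^\circ$, because $m_0$ does. So this curve carries an $A$-line bundle, and its residue fields split $A$. Lemma~\ref{lem:weil} thus gives a homomorphism
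\[
\Cl(\Gamma)/n\to k(X)^\times/N(k(X)).
\]
It kills $m'$, by C3. It kills every good point $m$, since there $A_{t(m)}\cong A\otimes k(m)$ and $\xi(m)$ is by definition a reduced norm from that algebra. By \eqref{eq:final} it kills $m_0$, whose image is the class of $h$. Hence $h\in N(k(X))$, and Theorem~\ref{thm:main} is proved. \qed

\section{Final remarks}\label{sec:final}

When the index is not squarefree, the cup product does not detect reduced norms even among unramified functions. So Theorem~\ref{thm:main} cannot be reduced to a Hasse principle for unramified $H^3$ in the way that Theorem~\ref{thm:kato} is reduced to Kato's theorem. Here is an example. Let $k=\Q(i)$, let $v$ be an odd place with residue field $\mathbb F_q$, and let $\pi,u\in k$ be a uniformizer and a nonsquare unit at $v$. Let $A$ be the symbol algebra $(u,\pi)_4$, and let $X$ be the product of the smooth projective curves given by
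\[
\eta^2(w^2-u)=\pi\qquad\text{and}\qquad y^2=x(x-1)(x-\pi^2).
\]
The function $h=x^2$ is unramified, since its divisor is divisible by $4$. The first curve splits $2[A]$, so $[A]\cup(h)=0$.

To see that $h$ is not a norm, put $x=\pi z$ and extend $v$ to $k_v(X)$ so that $w$ and $z$ are units with algebraically independent residues. Then $\eta$ is a uniformizer and the residue field is $\mathbb F_q(w,z)$. The class of $A$ is $(u,w^2-u)_4+(u,\eta)_2$. Over the completion, $A$ is therefore a division algebra whose residue algebra is the quaternion division algebra $(\sqrt u,w^2-u)$ over $\mathbb F_{q^2}(w,z)$. The residue of the reduced norm of a unit is the norm to $\mathbb F_q(w,z)$ of a reduced norm from this quaternion algebra, so its order at $z=0$ is divisible by $4$. Since $\pi^2\in N(k_v)$, it follows that $h=\pi^2z^2\notin N(k_v(X))$.

The hypothesis $\dim X=2$ enters above all through the smoothness of $Q$ over $\Lambda$. In higher dimension, an $A$-line bundle on a divisor need not survive a deformation of the divisor, and our method gives nothing.

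The hypothesis that $A$ is defined over $k$ allows us to join $A$ to the split algebra by a family in which the condition $A_t\cong A$ satisfies the Hasse principle. We do not know whether Theorem~\ref{thm:main} holds for arbitrary Azumaya algebras on $X$.

\end{document}
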